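\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bC}{\mathbf C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\st}{{}^{*}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title{Residually finite boundedly generated groups are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the profinite completion of a boundedly generated group is a closed subgroup of $\GL_n(\widehat\Z)$ for some $n$. It follows that every residually finite boundedly generated group is linear over $\Q$. This answers questions of Tavgen, of Bass, and of Pyber and Segal.
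\end{abstract}

\section{Introduction}

A group $G$ is called \emph{boundedly generated}, or \emph{BG}, if it has elements $g_1,\ldots,g_k$ such that
\begin{equation}\label{BG}
G=\langle g_1\rangle\langle g_2\rangle\cdots\langle g_k\rangle .
\end{equation}
The best known examples are $\mathrm{SL}_n(\Z)$ for $n\ge3$, many other $S$-arithmetic groups of higher rank \cite{CK,Tav}, and the finitely generated soluble groups of finite rank \cite{Kro}. A general BG group need not resemble these: Muranov \cite{Mur} has constructed one that is infinite and simple. For residually finite groups the following question has been open since the early 1990s. It is due to Tavgen (see \cite{Sury}), and Pyber and Segal \cite{PS} single it out as the main problem about such groups.

\begin{itemize}
\item \emph{Is every residually finite BG group linear?}
\end{itemize}

\noindent Bass asked the same question for groups with FAb, that is, with no infinite virtually abelian quotient.

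Ab\'ert, Lubotzky and Pyber \cite{ALP} proved that BG linear groups in positive characteristic are virtually abelian, and gave a structure theorem for the profinite completion of a BG group with FAb. Pyber and Segal \cite{PS} proved that residually finite-soluble BG groups are linear, and that every infinite residually finite BG group has an infinite linear image. They asked whether this image can be chosen not virtually soluble when the group itself is not. Shusterman \cite{Shu} later bounded the number of generators of subgroups of finite index.

We answer the three questions affirmatively.

\begin{theorem}\label{main}
Every residually finite BG group is isomorphic to a subgroup of $\GL_n(\Q)$ for some $n$.
\end{theorem}

\noindent Standard facts about finitely generated linear groups, together with Theorem \ref{PSthm} below, now give

\begin{corollary}
There are only countably many residually finite BG groups. Each is virtually torsion-free and has soluble word problem. Each either contains a non-abelian free subgroup or is virtually soluble of finite rank.
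\end{corollary}

Theorem \ref{main} is a consequence of a result about arbitrary BG groups. A profinite group is \emph{adelic} if it is isomorphic to a closed subgroup of $\GL_n(\widehat\Z)=\prod_p\GL_n(\Z_p)$ for some $n$.

\begin{theorem}\label{adelic}
The profinite completion of every BG group is adelic.
\end{theorem}

\noindent In the opposite direction, Liebeck and Pyber \cite{LiP} proved that every finitely generated adelic group is a product of finitely many procyclic subgroups.

\bigskip
\textbf{Further results}
\medskip

The chief obstacle is the presence of field automorphisms. A priori, $G$ might map onto infinitely many groups like $\mathrm{P\Gamma L}_2(p^f)$ with $f\to\infty$. The hypothesis FAb rules this out at once. In general we exclude it by means of

\begin{theorem}\label{semi}
Let $\bH$ be a split adjoint simple algebraic group and $\F$ a field. Let $G$ be a BG subgroup of $\bH(\F)\rtimes\Aut(\F)$ whose image in $\Aut(\F)$ is abelian, and suppose that $G_0=G\cap\bH(\F)$ is Zariski dense in $\bH$. Then $\F$ has characteristic $0$, and $\mathrm{Ad}(G_0)$ spans a finite-dimensional $\Q$-algebra.
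\end{theorem}

The proof uses (\ref{BG}) itself, and not only its consequences for finite quotients. As in the work of Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} on anisotropic groups, one has to control linear relations between powers of eigenvalues. Here the eigenvalues are moved by field automorphisms, so they need not lie in a group of finite rank, and the field may be perfect of positive characteristic. Section \ref{powers} supplies a suitable independence theorem, and Section \ref{semisec} deduces Theorem \ref{semi}. Sections \ref{nonab} and \ref{ab} describe the chief factors of $\widehat G$. The representations are constructed in Sections \ref{split} and \ref{final}.

We use the classification of finite simple groups, and the following special case of the main results of \cite{PS}.

\begin{theorem}\label{PSthm}
\emph{(\cite{PS}, Theorems 1.1 and 1.2)} The finite soluble quotients of a BG group have bounded Pr\"ufer rank. A residually finite soluble BG group is minimax.
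\end{theorem}

\noindent We also use without comment the fact that BG passes to quotients and to subgroups of finite index. We do not know whether Theorem \ref{adelic} holds for finitely generated groups $G$ such that only $\widehat G$ is boundedly generated.

\bigskip
\textbf{Deduction of Theorem \ref{main}.}
\medskip

Let $G$ be residually finite and satisfy (\ref{BG}). By Theorem \ref{adelic}, $G$ is a matrix group over a finitely generated subring of $\widehat\Z$. This ring is reduced and torsion-free, so it embeds in a finite product of domains of characteristic $0$. It therefore suffices to treat a BG subgroup $G$ of $\GL_n(R)$, where $R$ is a domain finitely generated over $\Q$.

Let $\mathfrak n$ be a maximal ideal of $R$, and let $\mathbf G_j$ be the Zariski closure of the image of $G$ acting on the $\Q$-space $(R/\mathfrak n^j)^n$. Each $g_i$ has at most $e=n\dim_\Q R/\mathfrak n$ distinct eigenvalues on this space, so $\dim\mathbf G_j\le k(e+1)$. The epimorphisms $\mathbf G_{j+1}\to\mathbf G_j$ have unipotent, hence connected, kernels. They are therefore isomorphisms for large $j$. As $\bigcap\mathfrak n^j=0$, the group $G$ acts faithfully on $(R/\mathfrak n^j)^n$ for large $j$.

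\section{Powers in difference fields\label{powers}}

In this section $\Bbbk$ is the algebraic closure of a prime field, $\K$ is an algebraically closed extension of $\Bbbk$ with finite transcendence basis $t_1,\ldots,t_r$, where $r\ge1$, and $\sigma$ is an automorphism of $\K$. We write $\st X$ for the ultrapower of $X$ with respect to a fixed non-principal ultrafilter on $\mathbb N$, and put
\[
\Omega=\st\K,\qquad\Omega_0=\st\Bbbk .
\]
A field between $\Omega_0$ and $\Omega$ is \emph{small} if it has finite transcendence degree over $\Omega_0$. Let
\[
E=\{x\in\Omega\mid \Omega_0(\sigma^jx\mid j\in\Z)\text{ is small}\}.
\]
This is an algebraically closed $\sigma$-invariant field. It contains $\K$, and it contains every $x$ for which the $\sigma^jx$ are algebraically dependent over $E$.

The power $x^n$ is defined for $x\in\Omega^\times$ and $n\in\st\Z$, and $\Omega^\times/\Omega_0^\times$ is a vector space over $\st\Q$. Let $U\le\Omega^\times$ be the inverse image of the $\st\Q$-span of $E^\times/\Omega_0^\times$. We shall prove

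\begin{proposition}\label{mann}
Elements of $U$ lying in distinct cosets of $E^\times$ are linearly independent over $E$.
\end{proposition}

\begin{proposition}\label{generic}
There exist $m_1,m_2,\ldots\in\st\Z$ with the following property. If $\mu_1,\ldots,\mu_s\in\K^\times$ are multiplicatively independent modulo $\Bbbk^\times$, then the elements $\mu_i^{m_l}$ are algebraically independent over $\Omega_0\K$.
\end{proposition}

\subsection{Two lemmas on fields}

By the \emph{locus} of a tuple over an algebraically closed field we mean the variety over that field of which it is a generic point.

\begin{lemma}\label{mixing}
Let $B$ be a small field and $w$ a finite tuple in $\Omega$. Then $E(\sigma^jw)$ and $EB$ are linearly disjoint over $E$ for all large $j$.
\end{lemma}

\begin{proof}
Let $T[a,b)$ be the algebraic closure of $E(\sigma^jw\mid a\le j<b)$. The function $n\mapsto\td(T[0,n)/E)$ has non-increasing increments, so it equals $\delta n+c$ for large $n$. Hence $T[0,n)\cap T[n,\infty)$ has transcendence degree at most $c$ over $E$ for large $n$. Let $x\in\bigcap_nT[n,\infty)$, say $x\in T[0,s)$. Then $x,\sigma x,\ldots,\sigma^{n-s}x$ lie in $T[0,n)\cap T[n,\infty)$, so $x\in E$.

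The locus over $T[n,\infty)$ of a transcendence basis of $B/\Omega_0$ increases with $n$, so it is eventually constant. It is then defined over $\bigcap_nT[n,\infty)=E$. Thus $EB$ and $T[n,\infty)$ are algebraically independent over $E$ for large $n$. They are linearly disjoint because $E$ is algebraically closed.
\end{proof}

\begin{lemma}\label{web}
Let $C\subseteq A_0,A_1,\ldots,A_N$ be algebraically closed subfields of $\Omega$, with each $A_i$ of finite transcendence degree over $C$. Suppose that $A_i$ is algebraically independent from $A_0$ over $C$ for each $i\ge1$. Then
\[
(A_0^\times\cap A_1^\times\cdots A_N^\times)/C^\times
\]
has finite rank.
\end{lemma}

\begin{proof}
Let $x_i$ be a transcendence basis of $A_i/C$, and put $F=C(x_0,\ldots,x_N)$ and $\Gamma_i=\Aut(A_i/C(x_i))$. The group $\Aut(\overline F/F)$ preserves each $A_i$, and has open image in $\Gamma_0\times\Gamma_i$ for $i\ge1$. So $\Gamma_0$ has an open subgroup $\Gamma$ such that each $g\in\Gamma$ extends, for each $i\geq 1$, to some $g_i\in\Aut(\overline F/F)$ acting trivially on $A_i$.

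Let $e\in A_0^\times\cap A_1^\times\cdots A_N^\times$. The operator $(g_1-1)\cdots(g_N-1)$ kills $A_1^\times\cdots A_N^\times$, so $(g-1)^N$ kills $e$. As $e$ has a finite orbit, $g$ fixes the image of $e$ in $A_0^\times\otimes\Q$. Hence some power of $e$ lies in the finite separable extension $F_0$ of $C(x_0)$ corresponding to $\Gamma$.

Let $X_0$ be a normal projective model of $F_0$. Choose a smooth model $X$ of $FF_0$ on which the dominant maps $X\to X_0\times\mathbb A^{|x_i|}$, $i\ge1$, are defined and flat. All but finitely many prime divisors $P$ of $X_0$ meet the open image of $X$. For such $P$, a component of its inverse image in $X$ dominates each $P\times\mathbb A^{|x_i|}$, by flatness. So the valuation $v_P$ has an extension to $\overline F$ that is trivial on $A_1,\ldots,A_N$, and hence on $e$. The elements of $F_0^\times$ with divisor supported on a fixed finite set form a finitely generated group modulo $C^\times$. The lemma follows.
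\end{proof}

\subsection{Levels}

In this subsection the characteristic is $p>0$. Let $L$ be the separable closure of $\Bbbk(t_1,\ldots,t_r)$ in $\K$. The \emph{level} of $x\in\K$ is
\[
\ell(x)=\sup\{\nu\in\Z\mid x\in L^{p^\nu}\}.
\]
It is finite unless $x\in\Bbbk$. Since the $\sigma^{\pm1}t_i$ all lie in some $L^{p^{-c}}$, the automorphism $\sigma$ changes levels by at most $c$. Extend $\ell$ to $\Omega$, and for $\nu\in\st\Z$ put
\begin{align*}
L_\nu&=\{x\in\Omega\mid\ell(x)\ge\nu-i\text{ for some }i\in\mathbb N\},\\
C_\nu&=\{x\in\Omega\mid\ell(x)\ge\nu+i\text{ for all }i\in\mathbb N\}.
\end{align*}
These are algebraically closed $\sigma$-invariant fields, depending only on the class of $\nu$ in $\st\Z/\Z$. The automorphism $x\mapsto x^{p^\nu}$ of $\Omega$ commutes with $\sigma$, preserves $E$, and adds $\nu$ to all levels.

Call the class of $\nu$ a \emph{jump} of a small field $B$ if $\td(BL_\nu/L_\nu)<\td(BC_\nu/C_\nu)$. There are only finitely many jumps, and they include the level of each element of $B\smallsetminus\Omega_0$.

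Write $C=C_0$ and $\mathrm{gr}=L_0^\times/C^\times$. For $x\in L_0^\times$, the class of $x^n$ in $\mathrm{gr}$ depends only on the image of $n$ under the natural epimorphism $\st\Z\to\Z_p$. So $\mathrm{gr}$ is a vector space over $\Q_p$.

The next lemma is an inequality of Ax--Schanuel type for $p$-adic powers. Results of this kind are due to Kowalski \cite{Kow}; we prove the form that we need.

\begin{lemma}\label{AS}
Let $F\subseteq L_0$ be a finitely generated extension of $C(t_1,\ldots,t_r)$. Then the kernel of $(F^\times/C^\times)\otimes\Q_p\to\mathrm{gr}$ has dimension at most $\td(F/C)-r$.
\end{lemma}

\begin{proof}
Replacing $F$ by some $F^{p^i}(t_1,\ldots,t_r)$, we may assume that $F\subseteq\st L$. Take an $e$-dimensional subspace of the kernel. The group $F^\times/C^\times$ is free abelian, so this subspace meets $(F^\times/C^\times)\otimes\Z_p$ in a direct summand. Approximating a basis of this summand modulo $p^i$, we obtain $z_1^{(i)},\ldots,z_e^{(i)}\in F^\times$ for $i\ge1$, with
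\[
z_l^{(i+1)}/z_l^{(i)}\in F^{p^i},\qquad z_l^{(i)}\in(\st L)^{p^i},
\]
and with the $z_l^{(1)}$ independent in $F^\times/F^{\times p}$.

Let $F_i\subseteq\st L$ be obtained from $F$ by adjoining the $p^i$th roots of the $z_l^{(i)}$. Then $F_i=FF_{i+1}^p$. So the degrees $[F_{i+1}:F_i]$ are non-decreasing and bounded, and they equal some $p^\rho$ for $i\ge i_0$. Replace $F$ by $F_{i_0}$, and $z_l^{(i)}$ by the $p^{i_0}$th root of $z_l^{(i+i_0)}$. The conditions above are preserved, since $F_{i_0}^{p^{i_0}}\subseteq F$, and now $[F_i:F]=p^{\rho i}$ for all $i$.

The forms $\omega_l=dz_l^{(i)}/z_l^{(i)}$ on $F/C$ do not depend on $i$, and they span an $F$-space of dimension $\rho$. Say $\omega_1,\ldots,\omega_\rho$ is a basis. Then $z_1^{(i)},\ldots,z_\rho^{(i)}$ are $p$-independent, and comparing degrees gives
\[
F_i^{p^i}=F^{p^i}(z_1^{(i)},\ldots,z_\rho^{(i)}).
\]
Hence the coordinates of each $\omega_l$ lie in $F_i^{p^i}\subseteq(\st L)^{p^i}$ for every $i$, that is, in $C$. But the $\omega_l$ are independent over $\F_p$, and therefore over $C$: apply the Cartier operator to a shortest relation. So $e=\rho$.

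Finally, the derivations $\partial/\partial t_j$ of $\st L$ annihilate the $\omega_l$. Thus $\omega_1,\ldots,\omega_e$, $dt_1,\ldots,dt_r$ are independent over $F$, and $e+r\le\td(F/C)$.
\end{proof}

When powers of elements of $E$ are multiplied, cancellation may raise the level by an infinite amount. The key point is that the resulting classes in $\mathrm{gr}$ still come from a small field.

\begin{lemma}\label{leading}
Let $w\in U\cap L_0$. There is a small algebraically closed field $B\subseteq L_0$ such that the class of every $\sigma^jw$ in $\mathrm{gr}$ lies in the $\Q_p$-span of the image of $B^\times$.
\end{lemma}

\begin{proof}
We write $\Omega^\times/\Omega_0^\times$ additively. Choose $y_1,\ldots,y_s\in E^\times$ such that $w$ lies in the $\st\Q[\sigma^{\pm1}]$-module $W$ that they generate. Let $\rho$ be the rank of $W$, with $y_1,\ldots,y_\rho$ independent. Let $\mathcal R\subseteq\st\Q$ be the $\Q$-span of the numbers $p^\nu$, $\nu\in\st\Z$. This ring has a $\Q$-basis consisting of one $p^\nu$ for each class in $\st\Z/\Z$. Let $V\subseteq E^\times/\Omega_0^\times$ be the $\mathcal R[\sigma^{\pm1}]$-module generated by $y_1,\ldots,y_s$. Write $\overline V\subseteq\overline W$ for the images in $\mathrm{gr}$ of $V\cap L_0$ and $W\cap L_0$.

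\step{Step 1.} \emph{$\overline V$ has rank at least $\rho$ over $\Q[\sigma^{\pm1}]$.}

Let $Y$ be the algebraic closure of the field generated by $\Omega_0$ and the $\sigma^jy_i$. It is small. Let $V'$ be the $\Q[\sigma^{\pm1}]$-span of those $p^\nu y_i$ for which $-\nu$ is not a jump of $Y$. For these $\nu$, the field $CY^{p^\nu}$ is algebraically independent from $L_0$ over $C$. Given $e\in V'\cap L_0$, apply Lemma \ref{web} with $A_0$ the algebraic closure of $C(\sigma^je\mid j\in\Z)$. It shows that the $\sigma^je$ generate a group of finite rank modulo $C^\times$. Thus $V'\cap L_0$ maps into the torsion submodule of $\overline V$.

We may assume that the rank $\rho'$ of $\overline V$ is finite. By the preceding paragraph there is a $\Q[\sigma^{\pm1}]$-linear map $\psi:V\to\Q(\sigma)^{\rho'}$ that vanishes on $V'+(V\cap C)$, and whose kernel on $\overline V$ is the torsion submodule. Define
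\[
\Phi(v)=\sum_{\nu\in\st\Z/\Z}p^\nu\otimes\psi(p^{-\nu}v)\in\mathcal R\otimes_\Q\Q(\sigma)^{\rho'}.
\]
The terms do not depend on the representatives $\nu$. Almost all vanish, because $p^{-\nu}v\in V'$ for all but finitely many classes. The map $\Phi$ is $\mathcal R[\sigma^{\pm1}]$-linear.

Suppose that $v\in\ker\Phi$ is not $\Q[\sigma]$-torsion, and put $\nu=\ell(v)$. Then $\psi(p^{-\nu}v)=0$, so $P(\sigma)v\in C_\nu$ for some non-zero $P\in\Q[\sigma]$. We may repeat the argument with $P(\sigma)v$, and so on. This gives infinitely many jumps of one small field, namely the algebraic closure of $\Omega_0(\sigma^jv\mid j\in\Z)$, which is impossible. So $\ker\Phi$ is torsion. Hence $\Phi(y_1),\ldots,\Phi(y_\rho)$ are independent over the domain $\mathcal R[\sigma^{\pm1}]$, and $\rho\le\rho'$.

\step{Step 2.} \emph{Elements of $\overline V$ that are independent over $\Q[\sigma]$ are independent over $\Q_p[\sigma]$.}

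Their $\sigma$-translates are represented in a field of finite transcendence degree over $C$. The translates of one $\Q_p[\sigma]$-relation would give infinitely many independent $\Q_p$-relations, contrary to Lemma \ref{AS}.

\step{Conclusion.} Any $\rho+1$ elements of $W\cap L_0$ satisfy a relation over $\st\Z[\sigma^{\pm1}]$ whose coefficients are not all divisible by $p$. So $\overline W$ has rank at most $\rho$ over $\Q_p[\sigma^{\pm1}]$. By Steps 1 and 2 there exist $e_1,\ldots,e_\rho\in E\cap L_0$ and $0\ne P\in\Q_p[\sigma]$ such that $P(\sigma)$ maps the class of $w$ into the $\Q_p[\sigma^{\pm1}]$-span of the classes of the $e_i$. Take for $B$ the algebraic closure of the field generated by $\Omega_0$, all the $\sigma^je_i$, and $w,\sigma w,\ldots,\sigma^{\deg P}w$.
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{mann}]
Take a shortest counterexample, and write it as
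\[
1+w_2+\cdots+w_s=0
\]
with $1,w_2,\ldots,w_s\in U$ in distinct cosets of $E^\times$. We shall find a small field over which $\sigma^jw_2,\ldots,\sigma^jw_s$ are linearly dependent for every $j$. By Lemma \ref{mixing} they are then dependent over $E$ for large $j$, which contradicts minimality.

Put $D_h=\partial/\partial t_h$. Note that $D_h$ maps a small field on which it is defined into a small field, since the module of differentials of a small field over $\Omega_0$ is finite-dimensional.

In characteristic $0$, a power of each $w_i$ is a product of powers of finitely many elements $y$ of $E$. So $D_h\sigma^jw_i/\sigma^jw_i$ is an $\Omega_0$-linear combination of the $D_h\sigma^jy/\sigma^jy$, and all these lie in one small field. As $\sigma^jw_2\notin\Omega_0$, applying a suitable $D_h$ to $1+\sum\sigma^jw_i=0$ gives the required dependence.

In characteristic $p$ we combine differentiation with Frobenius descent, as is usual for unit equations (cf.\ \cite{DM}). Raising the relation to a power $p^\nu$, $\nu\in\st\Z$, we may assume that $\min\ell(w_i)=0$. Choose one field $B$ as in Lemma \ref{leading} for all the $w_i$. For each $j$ choose $e_j\in\Z$ so that the elements $w_{ij}=(\sigma^jw_i)^{p^{e_j}}$ lie in $\st L$, but not all in $(\st L)^p$. Approximating exponents in $\Q_p$ by exponents in $\Z[1/p]$, we find $z_{ij}\in B^\times$ with $w_{ij}/z_{ij}\in(\st L)^p$. Then $z_{ij}\in\st L$, and
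\[
\sum_{i\ge2}(D_hz_{ij}/z_{ij})\,w_{ij}=0 .
\]
This relation is non-trivial for some $h$. The algebraic closure of the field generated by $B$ and the $D_h(B\cap\st L)$ is therefore as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
In characteristic $p$, choose the $m_l$ so that the images of $1,m_1,m_2,\ldots$ in $\Z_p$ are independent over $\Q$. Lemma \ref{AS}, applied to $C(t_j,\mu_i)$, shows that the $\mu_i$ are $\Q_p$-independent in $\mathrm{gr}$. So the $\mu_i$ and $\mu_i^{m_l}$, $l\le N$, are multiplicatively independent modulo $C^\times$. They satisfy $Ns$ independent $\Q_p$-relations in $\mathrm{gr}$. By Lemma \ref{AS} again, $C(t_j,\mu_i,\mu_i^{m_l})$ has transcendence degree at least $Ns+r$ over $C$, as required.

In characteristic $0$, choose $1,m_1,m_2,\ldots$ independent over $\Q$. We may assume that the $\mu_i$ include a transcendence basis of $\K$. Adjoin logarithms $x_i$ of the $\mu_i$ to the differential field $(\Omega,D_1,\ldots,D_r)$. Then $m_lx_i$ is a logarithm of $\mu_i^{m_l}$. Ax's theorem (\cite{Ax}, Theorem 3) says that $e$ elements that are multiplicatively independent modulo constants generate, with their logarithms, a field of transcendence degree at least $e$ plus the rank of their Jacobian matrix. So the $x_i$, $\mu_i$ and $\mu_i^{m_l}$, $l\le N$, have transcendence degree at least $(N+1)s+r$ over the constants. The $x_i$ and $\mu_i$ account for at most $s+r$, and the result follows.
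\end{proof}

\section{Semilinear groups\label{semisec}}

Here we prove Theorem \ref{semi}. A \emph{Frobenius power} means a map $x\mapsto x^{p^e}$, $e\in\Z$, in characteristic $p$, and the identity in characteristic $0$.

\subsection{Reductions}

Let $\rho$ be a non-trivial absolutely irreducible representation of $\bH$ over the prime field, with $\rho=\mathrm{Ad}$ in characteristic $0$. Let $K$ be the field generated by the traces of $\rho(G_0)$, and $\Lambda$ the $K$-span of $\rho(G_0)$. By Burnside's theorem and the non-degeneracy of the trace form, $\Lambda$ has a $K$-basis in $\rho(G_0)$ of size $n=(\dim\rho)^2$.

Conjugation by $g\in G$ is a semilinear map of $\Lambda$, given by some $\alpha_g\in\Aut(K)$ and $c(g)\in\GL_n(K)$. We have
\[
c(gh)=c(g)\,\alpha_g(c(h)).
\]
The $\alpha_g$ form a finitely generated abelian group $A$. The field $K$ is generated by the $A$-translates of a finite tuple $x$. Indeed $G_0$ is finitely generated as a normal subgroup of $G$. We take for $x$ the coordinates of such generators and their inverses, the entries of the $c(g_i)$, and the structure constants and traces of our basis.

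If $K$ is algebraic over the prime field, it is therefore finite over it. As $\rho(G_0)$ is infinite, the theorem follows in that case. So \emph{we assume that $K$ is not algebraic over the prime field}, and seek a contradiction. Let $\K\supset\Bbbk$ be the algebraic closures of $K$ and of the prime field.

The Zariski closure $\bC$ of $c(G_0)$ is a connected almost simple group. If $\alpha_g=1$ then $c(g)$ normalizes the irreducible subgroup $\bC$ of the projective linear group $\Aut(\Lambda\otimes_K\K)$, so some power of $c(g)$ lies in $\bC$. For $g\in G_0$ the eigenvalues of $c(g)$ are the ratios of those of $\rho(g)$, and $\det\rho(g)=1$. Hence $\K$ is algebraic over the field generated by the eigenvalues of $c(G_0)$.

The elements of $A$ having a positive power that is a Frobenius power form a subgroup with torsion-free quotient. Passing to a subgroup of finite index in $G$ that contains $G_0$, and choosing the $g_i$ and $x$ afresh, we may assume that
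\[
A=A_0\times\Z^d,
\]
where $A_0$ consists exactly of the Frobenius powers in $A$.

If $d\ge1$, extend the first basis vector of $\Z^d$ to an automorphism $\sigma$ of $\K$. Extend each $\beta\in0\times\Z^{d-1}$ arbitrarily, and extend $(j,\beta)$ as $\sigma^j\beta$. Each box $J\subset\Z^d$ thus becomes a set of automorphisms of $\K$. If $d=0$, choose $\sigma\in\Aut(\K)$ with $\sigma t=t^q$, where $t\in K$ is transcendental and $q$ is a prime other than the characteristic. A \emph{box} then means a set $\{\sigma^j\}$ with $j$ ranging over an interval. Limits over boxes are taken as the shortest side tends to infinity. Put
\[
\bC_J=\prod_{\tau\in J}\tau\bC,\qquad c_J(g)=(\tau c(g))_{\tau\in J}.
\]

\begin{lemma}\label{dense}
$c_J(G_0)$ is Zariski dense in $\bC_J$.
\end{lemma}

\begin{proof}
Extend each $\tau\in J$ to $\overline\F$. It suffices to show that $g\mapsto(\tau g)_\tau$ maps $G_0$ onto a dense subgroup of $\bH^J$. If not, Goursat's lemma gives $\tau\ne\tau'$ in $J$ such that $\tau^{-1}\tau'$ agrees on $G_0$ with an automorphism of $\bH(\overline\F)$ having closed graph. Such an automorphism is composed of an inner automorphism, a graph automorphism, and an integral power of the Frobenius map or of a special isogeny \cite{St}. The last two kinds commute with field automorphisms. So $(\tau^{-1}\tau')^6$ agrees on $G_0$ with a Frobenius power followed by an inner automorphism. It is then a Frobenius power on $K$, contrary to the construction of $J$.
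\end{proof}

We shall compare upper and lower bounds for the transcendence degree of $c_J(g)$. The upper bounds come from

\begin{lemma}\label{shape}
Let $g\in\st G$. The entries of $c(g)$ are algebraic over the field generated by $\st\Bbbk$ and the following:\newline
\emph{(a)} at most $2k$ tuples $\theta x$ with $\theta\in\st A$;\newline
\emph{(b)} at most $k$ matrices $y\in\GL_n(\st K)$, such that $\beta y$ is algebraic over $y$ and the tuples in \emph{(a)}, for some $\beta=\beta(y)\ne0$ in a fixed finite subset of $\Z^d$;\newline
\emph{(c)} for each $i$ with $\alpha_{g_i}=1$, the $n_i$th powers of the eigenvalues of $\theta_ic(g_i)$, for some $n_i\in\st\Z$ and $\theta_i\in\st A$.\newline
If $g\in G$ the same holds without the stars.
\end{lemma}

\begin{proof}
Write $g=g_1^{n_1}\cdots g_k^{n_k}$. Then $c(g)$ is a product of matrices $y=\theta_ic(g_i^{n_i})$. Put $\alpha=\alpha_{g_i}$. If $\alpha=1$, the Jordan form expresses $y$ algebraically in terms of $\st\Bbbk$, $\theta_ix$ and the elements in (c). In general $g_i$ commutes with $g_i^{n_i}$, so
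\[
\theta_ic(g_i)\cdot\alpha(y)=y\cdot\theta_i\alpha^{n_i}c(g_i).
\]
If $\alpha$ is a non-trivial Frobenius power, this equation has only finitely many solutions $y$, so $y$ is algebraic over $\theta_ix$ and $\theta_i\alpha^{n_i}x$. If $\alpha\notin A_0$ it shows that $y$ is as in (b).
\end{proof}

In (b), the matrices $\tau y$ with $\tau\in J$ are algebraic over the $J$-translates of the tuples in (a), together with those $\tau y$ for which $\tau-\beta\notin J$. The latter have only $o(|J|)$ entries in all, uniformly in $g$.

The lower bounds come from

\begin{lemma}\label{growth}
Let $K_0\subseteq\cdots\subseteq K_N$ be algebraically closed fields, where $N\ge\dim\bC_J$, and let $B\le\bC_J(K_0)$ be Zariski dense. Suppose that $a_l\in\bC_J(K_l)$ has none of its $|J|$ components defined over $K_{l-1}$, for $1\le l\le N$. Then there exist $h_l\in B$ such that $a_1h_1\cdots a_Nh_N$ has transcendence degree $\dim\bC_J$ over $K_0$.
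\end{lemma}

\begin{proof}
Suppose $h_{l+1},\ldots,h_N$ chosen, and let $X$ be the locus over $K_l$ of $b=a_{l+1}h_{l+1}\cdots a_Nh_N$. It suffices to show that if $X\ne\bC_J$ then $a_lhb$ has transcendence degree greater than $\dim X$ over $K_{l-1}$, for some $h\in B$.

Otherwise $a_lhX$ is defined over $K_{l-1}$ for all $h\in B$. Let $(a',X')$ be an independent conjugate of $(a_l,X)$ over $K_{l-1}$, and put $u=a_l^{-1}a'$. Then $h^{-1}uhX'=X$ for all $h\in B$, hence for all $h\in\bC_J$. So $X$ is invariant under left multiplication by all $h^{-1}uhu^{-1}$. No component of $u$ is central, so these elements generate $\bC_J$. Thus $X=\bC_J$.
\end{proof}

\subsection{Infinite transcendence degree}

Suppose that $\td(\K/\Bbbk)$ is infinite; then $d\ge1$. For $X\subseteq\Z^d$ let $K_X$ be the algebraic closure of $\Bbbk(\beta x\mid\beta\in X)$. Thus $K_{\Z^d}=\K$.

\begin{lemma}\label{base}
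$\K$ has an algebraically closed subfield $K'$ such that $\td(\K/K')$ is infinite, while $\td(K'K_{\beta+J}/K')=o(|J|)$ for cubes $J$, uniformly in $\beta\in\Z^d$.
\end{lemma}

\begin{proof}
Choose a maximal subtuple $y$ of $x$ whose $\Z^d$-translates are algebraically independent, and let $\delta$ be its length. There is a finite $S\subset\Z^d$ such that every other entry $z$ of $x$ is algebraic over the $\beta y$ with $\beta\in S$ and the $\beta z$ with $\beta\in S$ lexicographically negative. So for finite $X$,
\begin{equation}\label{tX}
\delta|X|\le\td(K_X/\Bbbk)\le\delta|X|+|x|\cdot|\{\beta\in X\mid\beta+S\not\subseteq X\}|.
\end{equation}
If $\delta=0$ we take $K'=\Bbbk$.

Let $\delta>0$. Choose a cube $W$ so large that deleting a translate of $W$ from well inside a set $X$ lowers the right-hand side of (\ref{tX}) by at least $1$. We claim that $K_W\not\subseteq K_{\Z^d\smallsetminus W}$. Otherwise $K_W\subseteq K_{W'}$ for some finite $W'$ disjoint from $W$. We can then delete from a large cube $X$ a periodic array of translates of $W$, of fixed positive density, without changing $K_X$. This contradicts (\ref{tX}).

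Let $Y$ be the union of infinitely many disjoint translates of $W$, at exponentially growing distances, and put $K'=K_{\Z^d\smallsetminus Y}$. By the claim, the translates supply infinitely many algebraically independent elements over $K'$. A cube $\beta+J$ meets only $O(\log|J|)$ of the translates.
\end{proof}

By Lemmas \ref{shape} and \ref{base} we may fix $J$ so that $c_J(g)$ has transcendence degree less than $|J|$ over $K'$ for every $g\in G$. Here the elements in Lemma \ref{shape}(c) are algebraic over the tuples in (a).

Take a finitely generated $B\le c_J(G_0)$ whose closure has the greatest possible dimension. The identity component of this closure is normal in $\bC_J$, and it omits no factor since $c(G_0)$ is not periodic. So $B$ is dense. Let $K_0$ be the algebraic closure of the field generated by $K'$ and the entries of $B$.

Suppose that an algebraically closed field $K_{l-1}$ of finite transcendence degree over $K'$ has been found. For $\tau\in J$, the elements $g\in G_0$ with $\tau c(g)$ defined over $K_{l-1}$ form a subgroup. It has infinite index, as $K_{l-1}$ cannot contain all the eigenvalues of $\tau c(G_0)$. By B. H. Neumann's lemma these subgroups do not cover $G_0$. We can therefore choose $a_l\in c_J(G_0)$ and $K_l$ successively as in Lemma \ref{growth}. That lemma gives an element of $c_J(G_0)$ of transcendence degree $\dim\bC_J\ge|J|$, a contradiction.

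\subsection{Finite transcendence degree}

Now Section \ref{powers} applies to $(\K,\sigma)$. For $\theta\in\st A$, the algebraic closure of $\Omega_0\theta(K)$ is small and is invariant under every element of every box. In particular it lies in $E$. Let $g\in\st G$, and call the elements in Lemma \ref{shape}(c) the \emph{units of $g$}. There are at most $kn$ of them, and their $J$-translates lie in $U$. Lemma \ref{shape} gives:
\begin{quote}
$(\ast)$ The transcendence degree of $c_J(g)$ over the field generated by $\Omega_0$ and the $J$-translates of the units of $g$ is $o(|J|)$, uniformly in $g$.
\end{quote}

For $\gamma\in G$ with $\alpha_\gamma=1$, let $W_J(\gamma)$ be the $\Q$-subspace of $\K^\times/\Bbbk^\times$ spanned by the eigenvalues of the $\tau c(\gamma)$, $\tau\in J$. Its dimension is subadditive in $J$ and invariant under translation. So $\dim W_J(\gamma)/|J|$ tends to a limit $\delta(\gamma)$.

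\begin{lemma}\label{delta}
$\delta(\gamma)=0$.
\end{lemma}

\begin{proof}
Suppose not, and choose $N$ with $N\delta(\gamma)>kn+2$. Replacing $\gamma$ by a power, we may assume that $c(\gamma)\in\bC$. Let $\pi$ be a non-trivial composition factor of the natural representation of $\bC$ over $\K$, and write $\pi(g)$ for $\pi(c(g))$. The ratios of the eigenvalues of $\pi(\gamma)$ span the same $\Q$-space as the eigenvalues of $c(\gamma)$. With $m_l$ as in Proposition \ref{generic}, put
\[
a=\gamma^{m_1}h_1\cdots\gamma^{m_N}h_N\in\st G,
\]
where $h_l\in G_0$ are chosen so that
\begin{equation}\label{nonzero}
e_1\pi(\gamma^{m_1}h_1)\cdots e_N\pi(\gamma^{m_N}h_N)\ne0
\end{equation}
for all non-zero idempotents $e_l\in\K[\pi(\gamma)]$. This is possible: by Burnside's theorem each of these finitely many conditions defines a non-empty open subset of $\bC^N$.

Let $W$ be the $\Q[\sigma^{\pm1}]$-module generated by $W_J(\gamma)$, and $W^0$ its torsion submodule. Then $W^0$ is finite-dimensional, and is unchanged when $J$ is lengthened in the direction of $\sigma$. Consider
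\[
\iota:W^N\to U/E^\times,\qquad(\mu_1,\ldots,\mu_N)\mapsto\mu_1^{m_1}\cdots\mu_N^{m_N}.
\]
Torsion elements lie in $\ker\iota$. For a non-torsion element, Proposition \ref{generic} shows that the $\sigma$-translates of $\prod\mu_l^{m_l}$ are algebraically independent over $\Omega_0$. So $\ker\iota=(W^0)^N$. Put $\Xi_\tau=\iota(W_{\{\tau\}}(\gamma)^N)$, a space of dimension at most $Nn$. For large boxes that are long enough in the direction of $\sigma$ we have
\[
\dim\sum_{\tau\in J}\Xi_\tau\ge(kn+1)|J|.
\]

As $E^\times$ is divisible, Proposition \ref{mann} identifies the ring $E[U]$ with the group algebra over $E$ of the $\Q$-space $U/E^\times$. For a subspace $\Xi$ write $E(\Xi)$ for the field that it generates over $E$. An element of $E[U]$ whose support is not contained in $\Xi$ is transcendental over $E(\Xi)$. Group the eigenvalues of $\tau\pi(\gamma)$ according to their classes modulo $W^0$, and expand $\tau\pi(a)$ using the corresponding idempotents. The resulting terms belong to distinct elements of $U/E^\times$, and none vanishes, by (\ref{nonzero}). So the supports of the entries of $\tau\pi(a)$ together span $\Xi_\tau$.

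Let $\Xi$ be spanned by the $J$-translates of the units of $a$; then $\dim\Xi\le kn|J|$. We can choose $\tau_1,\ldots,\tau_s\in J$, with $s\ge|J|/(Nn)$, such that
\[
\Xi_{\tau_i}\not\subseteq\Xi+\Xi_{\tau_1}+\cdots+\Xi_{\tau_{i-1}}
\]
for each $i$. Then $c_J(a)$ has transcendence degree at least $s$ over $E(\Xi)$. This contradicts $(\ast)$.
\end{proof}

For any $g\in\st G$, the $J$-translates of the units of $g$ generate a group of rank at most $\sum\dim W_J(g_i)$ modulo $\Omega_0^\times$, the sum being over those $i$ with $\alpha_{g_i}=1$. By Lemma \ref{delta} and $(\ast)$ we may fix $J$ so that $c_J(g)$ has transcendence degree less than $|J|$ over $\Omega_0$ for all $g\in\st G$.

Choose $\gamma\in G_0$ such that $c(\gamma)$ has an eigenvalue outside $\Bbbk$, and put $a_l=c_J(\gamma^{m_l})$. Let $K_l$ be the algebraic closure of $\Omega_0\K(a_1,\ldots,a_l)$. By Proposition \ref{generic}, each component of $a_l$ has an eigenvalue outside $K_{l-1}$. Lemma \ref{growth}, with $B=c_J(G_0)$, now gives a contradiction. This completes the proof of Theorem \ref{semi}.

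\section{Non-abelian chief factors\label{nonab}}

Write $\mathrm{o}(X)$ for the greatest order of an element of a finite group $X$. If $G$ satisfies (\ref{BG}) then
\begin{equation}\label{order}
|X|\le\mathrm{o}(X)^k
\end{equation}
for every finite quotient $X$ of $G$. From now on `bounded' means bounded in terms of $G$, and $c$ denotes various constants depending only on $G$.

\medskip
\noindent\textbf{Definition} A BG group $G$ is \emph{standard} if it is equipped with a homomorphism onto a Zariski-dense subgroup of $\bS(\Z[1/m])$, where $\bS$ is a simply connected semisimple group over $\Z[1/m]$, possibly trivial, such that
\[
\widehat G\to\prod_{p\nmid m}\bS(\Z_p)
\]
is surjective and has prosoluble kernel. We also require that for $p\nmid m$ the group $\bS(\Z_p)$ be perfect, and that $\bS(\F_p)$ be a direct product of quasisimple groups with trivial Schur multiplier; this excludes only finitely many primes. For $p\mid m$ we interpret $\bS(\F_p)$ as $1$.
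\medskip

In a standard group, every subgroup of finite index contains a standard normal subgroup of finite index, with the same $\bS$ and a multiple of $m$. To find one, intersect its normal core with the kernels of the maps to $\bS(\F_p)$ for finitely many $p$, and discard these primes.

\begin{proposition}\label{standard}
Every BG group $G$ has a standard subgroup of finite index.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $S^t$ be a non-abelian chief factor of $\widehat G$, with $S$ simple. Then $G$ acts on it as a subgroup of $\Aut(S)\wr\mathrm{Sym}(t)$. As $|\Aut(S)|\le|S|^2$ and the elements of $\mathrm{Sym}(t)$ have order $e^{o(t)}$, inequality (\ref{order}) bounds $t$. It then gives $|S|\le c\cdot\mathrm{o}(\Aut(S))^k$. This fails for alternating groups of large degree and for classical groups of large rank. So $S$ has bounded order, or is of Lie type and of bounded rank.

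Only finitely many of these actions involve a group $S$ of given order. Omitting finitely many, we list the simple factors that occur as $S_i$, $i\in I$. There is a normal subgroup $G_1$ of finite index in $G$ that acts on each $S_i$ through a homomorphism
\[
G_1\to\bH_i(\F_{q_i})\rtimes\Aut(\F_{q_i})
\]
whose image contains $S_i$. Here $\bH_i$ is a split adjoint simple group of bounded rank, and $q_i$ is a power of a prime $p_i$.

\step{Step 2.} A non-principal ultrafilter on $I$ gives a homomorphism $G_1\to\bH(\F)\rtimes\Aut(\F)$ with abelian image in $\Aut(\F)$. The image of $G_1'$ is Zariski dense in $\bH$. Indeed, its closure is normalized by the generators of $G_1$ and contains their commutators. If it were proper, \L o\'s's theorem would place almost every $S_i$ in a proper closed subgroup of $\bH$ defined by equations of bounded degree. That is impossible when $|S_i|$ is large (\cite{LaP}, \S3).

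By Theorem \ref{semi}, $\F$ has characteristic $0$, and $\mathrm{Ad}(G_1')$ spans a finite-dimensional $\Q$-algebra. Choose a basis in $\mathrm{Ad}(G_1')$, and let $\psi$ be the representation of $G_1$ on this algebra by conjugation. Finitely many identities with rational coefficients say that the span of the basis is an algebra, that it contains the commutators of the generators of $G_1$, and that these generators act on it by $\psi$. For almost all $i$ the same identities hold over $\F_{q_i}$. The $\F_{p_i}$-span of the basis then contains $\mathrm{Ad}(S_i)$, so the kernel of $\psi$ modulo $p_i$ centralizes $S_i$.

This holds for every non-principal ultrafilter. Hence each prime occurs only finitely often among the $p_i$, and by compactness finitely many representations suffice for all but finitely many $i$. Let $\psi$ now denote their direct sum.

\step{Step 3.} Pass to a normal subgroup $G_2\leq G_1$ of finite index in $G$ whose image under $\psi$ has connected closure $\mathbf L$. Let $\bS$ be the simply connected cover of $\mathbf L/\mathrm{Rad}(\mathbf L)$. We may assume that the map $G_2\to(\mathbf L/\mathrm{Rad}(\mathbf L))(\Q)$ lifts to $\bS(\Q)$. This is because the cokernel of the covering map on rational points is abelian of finite exponent, while finitely generated subgroups of $\bS(\Q)$ are virtually torsion-free.

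By strong approximation \cite{Nori,Wei}, $\widehat G_2$ has open image in $\prod_{p\nmid m}\bS(\Z_p)$ for suitable $m$. The kernel of this map has soluble image under $\psi$ modulo $p$ for all large $p$. So for all but finitely many $i$ it acts on $S_i$ as a soluble group normalized by $S_i$, that is, trivially. The kernel is therefore virtually prosoluble. Passing to a subgroup of finite index and discarding finitely many primes, as described above, we obtain a standard group.
\end{proof}

\section{Abelian chief factors\label{ab}}

Call a simple $\F_pG$-module $V$ \emph{complemented} if the map $G\to G/\mathrm C_G(V)$ lifts to an epimorphism onto $V\rtimes G/\mathrm C_G(V)$. Every abelian non-Frattini chief factor of $\widehat G$ is complemented. We consider only finite $V$.

\begin{proposition}\label{comp}
Let $G$ be standard. Then the complemented modules have bounded dimension. Moreover, $G$ has a normal subgroup $G_1$ of finite index that acts on every complemented $\F_pG$-module, for every $p$, through its image in $\bS(\F_p)\times G_1/G_1'$.
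\end{proposition}

\begin{proof}
\textbf{Step 1.} A complemented module $V$ is induced from a primitive module $V_1$ for a subgroup $G_V$, of index $t$ say. Let $Y$ be the image of $G_V$ in $\GL(V_1)$. The finite quotients of $G$ do not involve arbitrarily large alternating groups, so $|Y|\le|V_1|^c$ by \cite{BCP}. Now (\ref{order}) gives $|V_1|^t\le(p|V_1|^ce^{o(t)})^k$. Hence $t$ is bounded.

Let $Z$ be a maximal abelian normal subgroup of $Y$. It spans a field $\F_q$. Put $n=\dim_{\F_q}V_1$ and $C=\mathrm C_Y(Z)$, so that $Y/C\le\Aut(\F_q)$. The generalized Fitting subgroup of $C$ is the central product of its Fitting subgroup, in which $Z$ has index at most $n^2$, and at most $\log_2n$ components. The group $C/Z$ acts faithfully on it, centralizing $Z$.

Apart from boundedly many of bounded order, the components come from distinct simple factors of the groups $\bS(\F_\ell)$. Those with $\ell\ne p$ have order at most $n^c$, by \cite{LS}, and those with $\ell=p$ have total order at most $p^c$. It follows that
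\[
|C:Z|\le p^c\,2^{c(\log n)^2}.
\]
As $q^n\le(p\cdot t!\cdot q^2|C:Z|)^k$ by (\ref{order}), we see that $n$ is bounded.

\step{Step 2.} If $p$ exceeds a suitable constant, let $T$ be the product of the components that come from $\bS(\F_p)$. Otherwise put $T=1$. In either case $|\mathrm C_C(T):Z|$ is bounded. Since $\bS(\F_p)$ is its own universal central extension, there is a $G_V$-equivariant epimorphism $\bS(\F_p)\to T$. Let $\varphi:G_V\to T$ be the resulting homomorphism. Then $g\in G_V$ acts on $V_1$ as
\[
\varphi(g)\chi(g),
\]
where $\chi:G_V\to\mathrm C_Y(T)$ is a homomorphism. The group $\mathrm C_Y(T)/Z$ has a normal subgroup of bounded order with cyclic quotient, so it has an abelian subgroup of bounded index. Hence $G$ has a normal subgroup $G_2$ of finite index, contained in every $G_V$, such that $\chi(G_2')\le Z$ for every $V$.

Once $\dim V$ is known to be bounded, so is $|\mathrm C_Y(T):Z|$. We can then arrange that $\chi(G_1)\le Z$ for every $V$, which gives the second assertion. If $T=1$ then $G_2$ has soluble image in $V\rtimes G/\mathrm C_G(V)$, and Theorem \ref{PSthm} bounds $\dim V$.

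It remains to exclude a sequence of modules with $T\ne1$ and $\dim V\to\infty$. For fixed $p$ the preceding argument applies to the kernel of $G_2\to\bS(\F_p)$, so $p\to\infty$ along this sequence. By Shapiro's lemma and restriction, $H^1(G_2,V_1)\ne0$ for large $p$. We now write $G$ for $G_2$. It suffices to show that infinitely many of the $V_1$ have a non-zero $G$-submodule of bounded dimension.

\step{Step 3.} Via $\varphi$, the module $V_1$ is semisimple for $\bS(\F_p)$. Its absolutely simple constituents are non-trivial and have dimension at most $n$. By Steinberg's theorem \cite{St} they come from restricted modules for $\bS$, whose highest weights must be bounded. Fix a rational representation of $\bS$ over $\Q$, with no trivial constituent, in which all these highest weights occur. Enlarge $m$ so that it is defined over $\Z[1/m]$, and let $\Lambda$ be the $\Z[1/m]$-algebra spanned by the image of $G$. For large $p$, the map $\varphi$ makes $V_1$ a $\Lambda$-module.

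Put $H=G''$, $\overline G=G/H$ and $B=G'/H$. Let $\mathcal V$ be an ultraproduct of the $V_1$. It is a $\Q$-space with commuting actions of $\Lambda$ and of $\overline G$, the latter via $\chi$, and $G$ acts diagonally. There is a cocycle $f:G\to\mathcal V$ that is not a coboundary. The ring $\Z[1/m]B$ acts through a subring $R$ of the ultraproduct of the fields $\F_q$. So $R$ is a domain and $\mathcal V$ is torsion-free over $R$.

Let $D$ be the set of all sums $\sum\lambda_if(h_i)$ with $\lambda_i\in\Lambda$, $h_i\in H$ and $\sum\lambda_i(h_i-1)=0$ in $\Lambda$. This is a $\Lambda$-module, and the identity
\[
f(ghg^{-1})=gf(h)-(ghg^{-1}-1)f(g)
\]
shows that it is invariant under $G$, hence under $\overline G$. Since $H$ is Zariski dense in $\bS$, the elements $h-1$ generate $\Lambda\otimes\Q$ as a left ideal. If $D$ were zero then $f|_H$ would be a coboundary, and as $\mathcal V^H=0$ so would $f$. Thus $D\ne0$.

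Let $M$ be the $(\Lambda\otimes\Z\overline G)$-submodule of $\mathcal V$ generated by $f(G)$, and let $M_1\subseteq D$ be a non-zero cyclic submodule. Both are finitely generated over $\Z[1/m]\overline G$.

\step{Step 4.} We choose a maximal ideal of $R$. First, there is a non-zero $r\in R$ such that $M_1$ and $M/M_1$ become free when the $\overline G$-conjugates of $r$ are inverted in $R$. This is P. Hall's argument \cite{Hall}. One reduces to a cyclic module and well-orders the monomials in a finite set of semigroup generators of $\overline G/B$. The factors of the resulting filtration are cyclic over $R$. By Dickson's lemma, those that are not free are killed by conjugates of finitely many non-zero elements.

Next, the metabelian group $\overline G$ is residually finite \cite{Hall}, hence minimax by Theorem \ref{PSthm}. So $B$ has a finitely generated subgroup $B_0$ such that $B/B_0$ is a $\varpi$-group, for some finite set of primes $\varpi$. The ring $R$ is integral over the image $R_0$ of $\Z[1/m]B_0$.

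Finally, $\Z[1/m]B$ is a finitely generated difference ring under the action of $\overline G/B$. By the Ritt--Raudenbush basis theorem (\cite{Lev}, \S2.5), each invariant prime ideal has a finite subset such that every invariant prime containing the subset contains the ideal. So for almost all $V_1$ the map $\Z[1/m]B\to\F_q$ factors through $R$. Its kernel $\mathfrak m$ is a $\overline G$-invariant maximal ideal of finite index in $R$. Fix one of these such that $r\notin\mathfrak m$, the residue characteristic $p$ is not in $\varpi$, and $R_0$ is normal at $\mathfrak m_0=\mathfrak m\cap R_0$. As $p\notin\varpi$ we have $\mathfrak mR_{\mathfrak m}=\mathfrak m_0R_{\mathfrak m}$. This ideal is finitely generated, so $\mathfrak a_j=pR+\mathfrak m^j$ has finite index for each $j$.

\step{Conclusion.} Let $G(p)$ be the kernel of $G\to(\Lambda/p\Lambda)^\times$. The cocycle $f$ defines an affine action of $G(p)$ on $M/\mathfrak a_jM$. The image is soluble and virtually metabelian, hence residually finite, and $H\cap G(p)$ acts by translations. Theorem \ref{PSthm}, applied to $G(p)$, bounds the rank of this group of translations independently of $j$. So the $\Lambda$-span of $f(H)$ has image of bounded order in $M/\mathfrak a_jM$.

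This image contains that of $M_1$. By the choice of $r$, the image of $M_1$ is a free $R/\mathfrak a_j$-module whose rank is the $R$-rank of $M_1$. Hence this rank is finite and $|R/\mathfrak a_j|$ is bounded. By Nakayama's lemma, $\mathfrak m$ is a minimal prime over $pR$. By going-down, $\mathfrak m_0$ is minimal over $pR_0$. So $R_0$ is algebraic over $\Z$, and so is $R$. Being generated by the conjugates of finitely many elements, $R$ lies in a number field.

Thus $\Q M_1$ is a non-zero finite-dimensional $G$-invariant subspace of $\mathcal V$. By \L o\'s's theorem, almost all $V_1$ have a non-zero $G$-submodule of bounded dimension.
\end{proof}

We can now separate the primes.

\begin{proposition}\label{structure}
Every BG group has a standard subgroup $G$ of finite index with the following properties.\newline
\emph{(i)} $\widehat G$ has a closed pronilpotent normal subgroup $F=\prod F_p$ with
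\[
\widehat G/F=\prod_{p\nmid m}\bS(\F_p)\times\mathcal A,
\]
where $\mathcal A$ is the profinite completion of a finitely generated abelian group.\newline
\emph{(ii)} For each prime $p$, the factor $\prod_{\ell\ne p}\bS(\F_\ell)$ lifts isomorphically to a closed normal subgroup of $\widehat G/\prod_{\ell\ne p}F_\ell$.
\end{proposition}

\begin{proof}
Start with a standard group, and take $G_1$ as in Proposition \ref{comp}. Shrink it to a standard normal subgroup $G$ that maps trivially to $\bS(\F_p)$ for the discarded primes. Let $\mathcal A$ be the completion of $G/G'$, and $F$ the kernel of the epimorphism $\widehat G\to\prod\bS(\F_p)\times\mathcal A$. Then $F$ is prosoluble, and it centralizes every non-Frattini chief factor of the completion of the original group. By Gasch\"utz's theorem $F$ is pronilpotent. This gives (i).

Let $D$ be a quasisimple direct factor of $\bS(\F_\ell)$, where $\ell\ne p$. In $\widehat G/\prod_{\ell'\ne p}F_{\ell'}$, let $D_1$ be the prosoluble residual of the inverse image of $D$. It is perfect and normal, and it maps onto $D$. Suppose that $D_1\cap F_p\ne1$. Then $D_1$ has a $G$-invariant quotient $\widetilde D$ with a normal subgroup $V$, a simple $\F_pG$-module, such that $\widetilde D/V=D$. Since $D$ has trivial multiplier, it acts non-trivially on $V$.

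As a $D$-module, $V$ is the sum of $a$ copies of a simple module, of dimension $n_1$ over its endomorphism field $\F_q$. For $g\in G$, the element $g^{|D|}$ centralizes $\widetilde D/V$ and acts on $V$ as an element of $\GL_a(q)$. An automorphism of $\widetilde D$ that centralizes both $V$ and $\widetilde D/V$ has order dividing $p$. The image of $G$ in $\Aut(\widetilde D)$ contains $V$, so (\ref{order}) gives
\[
q^{an_1}\le(|D|\,q^ap)^k .
\]
Hence $n_1\le2k+k\log_2|D|$. But $|D|\le\ell^c$, while $n_1\ge(\ell-1)/2$ by \cite{LS}. So $\ell$ is bounded, independently of $p$.

Discard these finitely many primes $\ell$ by passing to a subgroup of finite index, keeping $F$ and $\mathcal A$. Then $D_1\cong D$ for every $D$, and the product of the groups $D_1$ is the subgroup required in (ii).
\end{proof}

\section{A splitting lemma\label{split}}

We recall some results of P. Hall (see \cite{Hup}, III.10). A finite $p$-group $P$ with $|P:P^p|<p^p$ is regular. If $P$ is regular then $P^p$ consists of $p$th powers, $|P:P^p|$ is the number of solutions of $x^p=1$, and the indices $|P^{p^i}:P^{p^{i+1}}|$ do not increase with $i$. In particular $|Q:Q^p|\le|P:P^p|$ for all $Q\le P$. We call a pro-$p$ group regular if its finite quotients are regular.

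\begin{lemma}\label{H2}
Let $\bS$ be simply connected and semisimple over $\Z[1/m]$, and let $n\in\mathbb N$. If $p$ is large enough then $H^2(\bS(\Z_p),V)=0$ for every continuous $\F_p$-module $V$ of dimension at most $n$.
\end{lemma}

\begin{proof}
We may assume that $V$ is simple, so that it is a module for $\bS(\F_p)$. As before, $V\otimes\overline\F_p$ is a sum of modules of bounded highest weight. For large $p$ these are reductions of simple modules in characteristic $0$.

Choose a Borel subgroup $\mathbf B$ and a maximal torus $\mathbf T\le\mathbf B$ over $\Z_p$. Let $\mathfrak s\supseteq\mathfrak b\supseteq\mathfrak n$ be the Lie algebras of $\bS$, $\mathbf B$ and the unipotent radical of $\mathbf B$. For large $p$, the group $I=\exp(\mathfrak n+p\mathfrak s)$ is a torsion-free Sylow pro-$p$ subgroup of $\bS(\Z_p)$. Under the Lazard correspondence, $I/I^p$ corresponds to the $\F_p$-Lie algebra
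\[
\mathfrak i=\mathfrak n\ltimes(\mathfrak s/\mathfrak n),
\]
in which $\mathfrak s/\mathfrak n\cong\mathfrak b^*$ is an abelian ideal acting trivially on $V$.

Given an extension of $\bS(\Z_p)$ with kernel $V$, let $\widetilde I$ be the inverse image of $I$. It suffices to split $\widetilde I$ over $V$. For large $p$ the group $\widetilde I$ is regular. Since $I$ is torsion-free, this implies that $V\cap\widetilde I^p=1$. So it suffices to split $\widetilde I/\widetilde I^p$. By the Lazard correspondence, the obstruction is a $\mathbf T(\F_p)$-invariant element of $H^2(\mathfrak i,V)$.

A non-zero weight of bounded size is non-trivial on $\mathbf T(\F_p)$ when $p$ is large. We therefore need only show that
\[
H^2(\mathfrak n,V)^{\mathbf T},\qquad H^1(\mathfrak n,\mathfrak b\otimes V)^{\mathbf T},\qquad H^0(\mathfrak n,{\textstyle\bigwedge^2}\mathfrak b\otimes V)^{\mathbf T}
\]
all vanish. As $p$ and $V$ vary, these are computed by the reductions of finitely many complexes of finitely generated abelian groups. So it is enough to check the vanishing in characteristic $0$.

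There $H^i(\mathfrak n,N\otimes V)^{\mathbf T}=(H^i(\bS/\mathbf B,\mathcal N)\otimes V)^{\bS}$, where $\mathcal N$ is the bundle associated to the $\mathbf B$-module $N$. The structure sheaf of $\bS/\mathbf B$ has no higher cohomology, and the space of global sections of the tangent bundle is $\mathfrak s$ \cite{Bott}. The first fact disposes of the first group. The two together, with the sequence $0\to\mathfrak b\to\mathfrak s\to\mathfrak s/\mathfrak b\to0$, dispose of the second. Finally, a $\mathbf B$-map $V^*\to\bigwedge^2\mathfrak b\subseteq\bigwedge^2\mathfrak s$ is an $\bS$-map. It is zero because the conjugates of $\mathfrak b$ intersect in $0$.
\end{proof}

\section{Proof of Theorem \ref{adelic}\label{final}}

By inducing representations we may assume that $G$ is as in Proposition \ref{structure}. The groups $\prod\bS(\Z_p)$ and $\mathcal A$ are adelic, and the kernel of the map from $\widehat G$ to their product lies in $F$. A closed subgroup of $F$ is the product of its intersections with the $F_p$. It therefore suffices to prove

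\begin{proposition}
For each prime $p$ there is a continuous representation of $\widehat G$ over $\Z_p$, of bounded degree, that is faithful on $F_p$.
\end{proposition}

\begin{proof}
Let $X_p$ be the quotient of $\widehat G/\prod_{\ell\ne p}F_\ell$ by the subgroup in Proposition \ref{structure}(ii). Thus $F_p$ embeds in $X_p$, with quotient $\bS(\F_p)\times\mathcal A$. The kernel of $\widehat G\to X_p$ has finite image in every group $\GL_n(\Z_p)$, and it has trivial image in $\bS(\Z_p)$ for $p\nmid m$. Write $\mathcal A_{p'}$ for the $p'$-part of $\mathcal A$, and let $P$ be the kernel of $X_p\to\bS(\F_p)\times\mathcal A_{p'}$. This is a pro-$p$ group.

\step{Step 1.} Let $n$ bound the dimensions in Proposition \ref{comp}, and put $e=\prod_{i=1}^n(p^i-1)$. On a complemented $p$-chief factor, $\mathcal A$ acts by scalars from a field of degree at most $n$ over $\F_p$. So the inverse image of $\mathcal A_{p'}^e$ centralizes all non-Frattini chief factors of $X_p$. It is therefore pronilpotent, say $P\times O$. The group $X_p/P^pO$ has exponent at most $pe|\bS(\F_p)|$, so (\ref{order}) gives
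\[
|P:P^p|\le p^c .
\]

The group $X_p/O$ is virtually pro-$p$, and it has finite rank by Theorem \ref{PSthm}. Hence it is linear over $\Z_p$ (\cite{DDMS}, Theorem 7.19). This gives a representation faithful on $F_p$. Suppose that the least degree of such a representation tends to infinity along some sequence of primes. We fix a non-principal ultrafilter on this sequence, to which `almost all' will refer.

\step{Step 2.} For large $p$ the group $P$ is regular. Let $Q\le P$ be the kernel of the epimorphism $X_p\to\bS(\Z_p)\times\mathcal A_{p'}$, and put $\overline Q=Q/Q^p$. Then $|\overline Q|=p^u$ with $u\le c$, and we may assume that $u$ is constant. Applying Lemma \ref{H2} to successive chief factors in $\overline Q$, we get
\[
X_p/Q^p\cong\overline Q\rtimes(\bS(\Z_p)\times\mathcal A_{p'}).
\]
This group acts on the quotient of $\F_p\overline Q$ by the $(u+1)$th power of the augmentation ideal, with $\overline Q$ acting by multiplication and the complement by conjugation. The module has bounded dimension. By Jennings' description of the dimension subgroups, it is faithful for $\overline Q$.

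Choose a basis adapted to a composition series of this module. Add a second block, the reduction of a fixed faithful representation of $\bS$. We obtain representations $\eta_p:G\to\GL_N(\F_p)$, where we may take $N$ constant.

\step{Step 3.} The ultraproduct of the $\eta_p$ is a representation $\eta:G\to\GL_N(R)$, where $R$ is a finitely generated domain of characteristic $0$. Let $\mathbf L$ be the Zariski closure of its image; it maps onto $\bS$. Let $\mathbf U\le\mathbf L$ be the subgroup acting trivially on the second block and on the factors of the chosen flag in the first block. This is a unipotent normal subgroup.

For almost all $p$, the representation $\eta_p$ is obtained from $\eta$ by a homomorphism $R\to\F_p$ at which $R$ is smooth over $\Z$ and these groups have good reduction. Then $\overline Q$ embeds in $\mathbf U(\F_p)$, so $\dim\mathbf U\ge u$. By Hensel's lemma the smooth point lifts to an embedding $R\to\Z_p$. Thus $\eta$ gives a continuous representation
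\[
\psi_p:\widehat G\to\GL_N(\Z_p).
\]

Let $\Gamma$ be its image. The Lie algebra $\mathfrak l$ of $\mathbf L$ is the algebraic hull of the Lie algebra of $\Gamma$. So the latter contains $[\mathfrak l,\mathfrak l]$, by Chevalley's theorem, and it maps onto the Lie algebra of the largest vector group quotient of $\mathbf L^0$. Hence $\dim\Gamma$ is at least the dimension of the semisimple part of $\mathbf L$ plus that of its unipotent radical. In particular
\[
\dim\Gamma\ge\dim\bS+u .
\]

\step{Conclusion.} Modulo a finite normal subgroup, $\Gamma$ is a quotient of $X_p$. The image $Q_1$ of $Q$ in this quotient has dimension at least $u$. The indices $|Q_1^{p^i}:Q_1^{p^{i+1}}|$ are non-increasing, with limit $p^{\dim Q_1}$. The corresponding indices for $Q$ are at most $p^u$. Therefore
\[
|Q:Q^{p^i}|\le p^{ui}\le|Q_1:Q_1^{p^i}|
\]
for every $i$, and so $Q\to Q_1$ is injective.

An element of $F_p\cap\ker\psi_p$ maps trivially to $\bS(\Z_p)$. It therefore lies in $Q$, and so it is trivial. Thus $\psi_p$ has degree $N$ and is faithful on $F_p$ for almost all $p$. This contradicts the choice of the sequence, and completes the proof.
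\end{proof}

\end{document}
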